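\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\newcommand{\Xh}{\widehat{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\pt}{[pt]}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\vd}{vd}
\DeclareMathOperator{\vir}{vir}
\DeclareMathOperator{\Res}{Res}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
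\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{A closed blowup formula for virtual invariants of semistable sheaves on projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We write every tautological virtual integral for sheaves on the blowup of a smooth projective surface as an explicit finite sum of such integrals for the surface itself. The formula holds for every surface, polarization and Chern character of positive rank. Strictly semistable sheaves are allowed, and are counted as in Joyce's theory for slope stability. In particular we determine the universal series whose existence was proved by Kuhn and Tanaka for coprime rank and degree. We also express the blowup operator through the theta function of a deformed Seiberg--Witten curve, and we extend the blowup formula for the virtual $\chi_y$-genus to all first Chern classes.
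\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Blowing up alters a projective surface only near one point, so one expects its sheaf-counting invariants to change by a rule that does not depend on the surface. Kuhn and Tanaka \cite{KT} showed that this is so for virtual integrals when rank and degree are coprime. Their formula involves universal power series defined by a recursion. In this paper we give the formula in closed form, for all tautological integrands, and with no condition on rank and degree.

\paragraph{Blowup formulae for virtual invariants.}
Let $X$ be a smooth complex projective surface with polarization $H$. Let $p:\Xh\to X$ be the blowup at a point $o$, with exceptional curve $C$. For rank two Donaldson invariants, Fintushel and Stern \cite{FS} found a blowup formula in terms of elliptic functions. In higher rank, gauge theory leads to hyperelliptic theta functions \cite{MM}, \cite{EGM}.

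For more general integrands, Nakajima and Yoshioka \cite{NY2}, \cite{NY3} connected the moduli spaces on $X$ and $\Xh$ by spaces of $m$-stable sheaves, and derived a blowup algorithm for framed sheaves on $\mathbb{P}^2$. Kuhn and Tanaka carried this over to arbitrary $X$. Their structure theorem \cite[Theorem 1.5]{KT} has the form
\begin{equation}\label{eq:KT}
\int_{M_{\Xh}(\widehat c)}\Phi=\sum_{n\geq0}\int_{M_X(c+n\pt)}\Phi\cdot\Omega_n .
\end{equation}
It assumes that the rank $r$ is prime to $c_1\cdot H$ and that $\Phi$ has a multiplicativity property. The recursion for the $\Omega_n$ is not solved there. Kuhn, Leigh and Tanaka \cite{KLT} found the blowup factor for the virtual $\chi_y$-genus, again in the coprime case. Recently Li, Liu and Shi \cite{LLS} found it for Chern integrals of tautological bundles in rank one.

\paragraph{Invariants of semistable sheaves.}
We identify $K$-theory classes with their Chern characters, so that for instance $\cO_C(-m)=\cO_C-m\pt$. An \emph{integrand} is a polynomial $\Phi(E)$ in the slant products $\ch_i(E)/\sigma$, where $\sigma$ runs over the homology of the surface. Power series are treated degree by degree. This covers the characteristic classes of the virtual tangent bundle and of tautological complexes.

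For a class $c$ of rank $r\geq1$, we write $\int_{M_X(c)}\Phi$ for the pairing of $\Phi$ with Joyce's invariant \cite{Joy} of the slope semistable sheaves of class $c$. We define $\int_{M_{\Xh}(\widehat c)}$ in the same way, using slope semistability for $p^*H$. Both are constructed in \S\ref{sec:master}. We normalize the universal sheaf $F$ so that its restriction $V=F/\pt$ to a point has $c_1(V)=0$, and we put
\[
Y(z)=z^r+u_2z^{r-2}+u_3z^{r-3}+\cdots,\qquad u_i=(-1)^ic_i(V).
\]
This is a Laurent series in $z^{-1}$, because $V$ need not be a vector bundle.

If there are no strictly semistable sheaves, these are the usual virtual integrals. They are $r$ times the integrals over the stacks of oriented sheaves in \cite{KT}. Fixing the determinant amounts to inserting the point class of the Picard variety, which is an integrand.

\paragraph{Main results.}
Every Chern character on $\Xh$ is uniquely of the form $p^*c-k\cO_C$ with $k\in\Z$. Let $\Delta$ denote the Vandermonde product. For $m=(m_1,\dots,m_i)\in\Z_{\geq1}^i$ put $|m|=\sum m_b$ and
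\[
K_m(z_1,\dots,z_j;w_1,\dots,w_i)=
\frac{\Delta(z)^2\,\Delta(w)^2}{\prod_{a,b}(w_b-z_a)^2\,\prod_aY(z_a)\,\prod_bY(w_b)^{2m_b-1}} .
\]
Here $(w_b-z_a)^{-2}$ is expanded in powers of $z_a/w_b$. The symbol $\Res$ extracts the coefficient of the power $-1$ in each variable.

\begin{theorem}[Closed blowup formula]\label{th:main}
For every Chern character $c$ of rank $r\geq1$ on $X$, every $k\in\Z$ and every integrand $\Phi$,
\begin{multline*}
\int_{M_{\Xh}(p^*c-k\cO_C)}\Phi
=\sum_{\substack{i,j\geq0\\ j-i=k}}\ \sum_{m\in\Z_{\geq1}^i}
\frac{(-1)^{\binom k2+r|m|}}{i!\,j!}\\
\times\int_{M_X(c+|m|\pt)}\Res_{z,w}\,K_m(z;w)\,
\Phi\Big(p^*F-\sum_{a=1}^j\cO_Ce^{z_a}+\sum_{b=1}^i\cO_C(-m_b)e^{w_b}\Big).
\end{multline*}
Only finitely many terms are nonzero.
\end{theorem}

\begin{example}
Take $k=0$ and $\Phi=\Psi\cdot\mu(C)^d$, where $\mu(C)=-\ch_2(E)/[C]$ and $\Psi$ involves only homology classes of $X\setminus\{o\}$. Then $\mu(C)$ becomes $\sum w_b-\sum z_a$, and the residue is $\Psi$ times a class of degree $d-2r|m|$. So the integral vanishes for $0<d<2r$. For $d=2r$ it equals $(-1)^{r-1}\binom{2r-2}{r-1}\int_{M_X(c+\pt)}\Psi$. For $r=2$ this gives \cite[Theorem 1.3]{KT} without the assumption that $c_1\cdot H$ is odd.
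\end{example}

The classes $u_i$ with $i>r$ can be eliminated by means of the following relation.

\begin{theorem}[Seiberg--Witten relation]\label{th:sw}
Let $\Psi(F,z)$ be a polynomial in $z$ whose coefficients are integrands on $X$. Then
\[
\int_{M_X(c)}\Res_z Y(z)\Psi(F,z)+(-1)^r\int_{M_X(c+\pt)}\Res_z\frac{\Psi(F-\pt e^z,z)}{Y(z)}=0 .
\]
\end{theorem}

This is a counterpart, on a compact surface, of Nekrasov's Dyson--Schwinger equation \cite{Nek}. A rank one case is \cite[Proposition 4.1]{LLS}.

\paragraph{Explicit structure theorem.}
Suppose that $\Phi$ is defined for all classes of rank $r$ on $X$ and $\Xh$, with $\Phi(p^*F)=\Phi(F)$. We call $\Phi$ \emph{local} if
\[
\Phi(p^*F+A\,\cO_C+B\,\pt)=\Phi(F)\,R(V,A,B)
\]
for all virtual bundles $A,B$ on the base. Here $R$ is a power series in the Chern classes of $V,A,B$, which may depend on their ranks. All the examples in \cite[\S7.2]{KT} are local. Indeed, for $E=p^*F+A\cO_C+B\pt$, the class $\chi(E,E)$ of $R\Hom(E,E)$ equals $\chi(F,F)+V^\vee(A+B)+B^\vee V+A^\vee A$.

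\begin{theorem}\label{th:structure}
Let $\Phi$ be local. The condition that
\begin{equation}\label{eq:curveR}
Y(z)+(-1)^rq\,R(V,0,-e^z)/Y(z)
\end{equation}
contain no negative powers of $z$ determines $u_{r+1},u_{r+2},\dots$ as power series in $q,u_2,\dots,u_r$. With these values, define $\Omega_n\in\Q[[u_2,\dots,u_r]]$ by
\begin{multline*}
\sum_{n\geq0}\Omega_nq^n=\sum_{j-i=k}\ \sum_{m\in\Z_{\geq1}^i}\frac{(-1)^{\binom k2+r|m|}q^{|m|}}{i!\,j!}\\
\times\Res_{z,w}K_m(z;w)\,R\Big(V,\ \sum_be^{w_b}-\sum_ae^{z_a},\ -\sum_bm_be^{w_b}\Big).
\end{multline*}
Then \eqref{eq:KT} holds with $\widehat c=p^*c-k\cO_C$, for every $c$ of rank $r$.
\end{theorem}

Let $\Theta_y$ be the multiplicative class of the series $z(1-ye^{-z})/(1-e^{-z})$. Put $T^{\vir}=\chi(\cO_X)-\chi(E,E)$, and let $\vd$ be its rank. The next result removes the coprimality assumption from the theorem of Kuhn, Leigh and Tanaka. Its proof uses their formula for framed sheaves.

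\begin{corollary}\label{cor:chiy}
Fix any $r\geq1$ and $c_1$, and let $0\leq k<r$. Let $\Psi$ be an integrand that involves only homology classes of $X\setminus\{o\}$. Summing over all $c$ with rank $r$ and first Chern class $c_1$, we have
\[
\sum_cx^{\vd}\int_{M_{\Xh}(p^*c-k\cO_C)}\Theta_y(T^{\vir})\Psi=\mathsf{Y}_k\cdot\sum_cx^{\vd}\int_{M_X(c)}\Theta_y(T^{\vir})\Psi,
\]
where
\[
\mathsf{Y}_k=\prod_{n>0}\big(1-(x^2y)^{rn}\big)^{-r}\sum_{k_1+\dots+k_r=k}(x^2y)^{\sum_{a<b}(k_a-k_b)^2/2}\,y^{\sum_{a<b}(k_a-k_b)/2}.
\]
\end{corollary}

\paragraph{The blowup operator as a theta function.}
The blowup formula has a version of Fintushel--Stern type for \emph{all} integrands. Define commuting derivations $s_n,t_n$ $(n\geq1)$ of the algebra of integrands on $\Xh$ by
\begin{align*}
\Phi(E-\cO_C(e^z-1))&=\exp\big(\textstyle\sum s_nz^n\big)\Phi(E),\\
\Phi(E-\pt(e^z-1))&=\exp\big(\textstyle\sum t_nz^n\big)\Phi(E).
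\end{align*}
They lower degrees by $n$ and annihilate the $u_i$. Put
\[
G(z)=\exp\big(\textstyle\sum s_nz^n\big),\qquad T(z)=(-1)^rq\exp\big(\textstyle\sum t_nz^n\big).
\]
Let $Y$ be determined from $q,u_2,\dots,u_r$ and $t$ by the condition that $Y+T/Y$ have no negative powers of $z$. Then
\begin{equation}\label{eq:weier}
Y-T/Y=b(z)\sqrt{Q(z)},
\end{equation}
where $Q$ is monic of degree $2r$, and $b=1+O(t)$ has no negative powers of $z$. The curve $\Sigma:v^2=Q(z)$ is a formal deformation of the Seiberg--Witten curve $v^2=(z^r+u_2z^{r-2}+\dots+u_r)^2-4(-1)^rq$. In \eqref{eq:tau} we write down a function $\tau_j(h)$ of an integer $j$ and a series $h(z)$. It is a value of the Riemann theta function of $\Sigma$, times the exponential of an explicit quadratic polynomial in $j$ and $\log h$.

\begin{theorem}\label{th:theta}
The Taylor coefficients in $s,t$ of
\[
\mathsf{B}_k=(-1)^{\binom k2}\,\tau_k\Big(-\frac{b\,G}{2T}\Big)
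\]
lie in $\Q[u_2,\dots,u_r,q^{\pm1}]$. Write $\mathsf{B}_k=\sum_nq^n\mathsf{B}_{k,n}$. Then for every $c$ of rank $r$ and every integrand $\Phi$,
\[
\int_{M_{\Xh}(p^*c-k\cO_C)}\Phi=\sum_n\int_{M_X(c+n\pt)}(\mathsf{B}_{k,n}\Phi)(p^*F).
\]
\end{theorem}

\begin{remark}
We use slope semistability because it is insensitive to modifications at $o$. When strictly semistable sheaves exist, the invariants for Gieseker stability, or for an ample class $p^*H-\varepsilon C$, may be different. Changes of this kind are the subject of the wall-crossing formulae in \cite{Moc} and \cite{Joy}, and we do not treat them here.
\end{remark}

\paragraph{Strategy of the proof.}
There are three steps.
\begin{enumerate}[label=\arabic*.]
\item \emph{Describe the $0$-semistable sheaves as a Grassmannian in two ways.} For stable sheaves this description is due to Nakajima and Yoshioka \cite[Theorem 4.1]{NY2}. It is also the starting point of \cite{JLZ} and \cite{LLS}. We need its derived version on the whole moduli stack.
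\item \emph{Pass to Joyce's Lie algebra.} Integration over either Grassmannian is the exponential of an inner derivation. It therefore commutes with the recursion that defines the invariants of semistable sheaves.
\item \emph{Cross the walls by a reflection.} The classes $\pm\cO_C(-1)$ generate a copy of $\mathfrak{sl}_2$. Its Weyl reflection gives the wall-crossing formula between $m$- and $(m+1)$-semistability. Composing these formulae with step 1 gives Theorem \ref{th:main} without any recursion.
\end{enumerate}
For Theorem \ref{th:theta} we write the integral over a large Grassmannian as a Hankel determinant and evaluate it on $\Sigma$. An integral of this type is evaluated in rank one in \cite{LLS}, using symplectic characters.

\paragraph{Structure of this paper.}
Section \ref{sec:residue} contains the algebra. Section \ref{sec:perverse} describes the moduli stacks, and Section \ref{sec:master} constructs their invariants. The results above are proved in Sections \ref{sec:proofs1} and \ref{sec:proofs2}.

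\subsection*{Conventions}
Cohomology has rational coefficients, extended to $\Q(y)$ when $\Theta_y$ occurs. The degree of a class is half its cohomological degree. Rational functions are expanded at infinity before $\Res$ is applied, so $\Res$ is the sum of all finite residues. Slopes on $\Xh$ refer to $p^*H$.

\section{Residues and Joyce's Lie algebra}\label{sec:residue}

\subsection{Integrands and functionals}
This subsection recalls Joyce's construction \cite[Chapter 4]{Joy} in the form that we need.

Let $S$ be $X$ or $\Xh$, and let $\alpha$ be a Chern character on $S$. Let $A$ be a nonnegatively graded, graded-commutative algebra. A \emph{family} of class $\alpha$ over $A$ is a formal sum $E=\sum_{i\geq0}\ch_i(E)$ with $\ch_i(E)\in(H^*(S)\otimes A)^{2i}$, whose component in $H^*(S)\otimes A^0$ is $\alpha\otimes1$. There is a universal family. It lives over the free graded-commutative algebra $\DD_\alpha$ on the slant products of positive degree, which is the algebra of integrands. We call $\Phi$ \emph{invariant} if $\Phi(Ee^z)=\Phi(E)$.

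A family on a point is a \emph{virtual bundle}. An example is $\chi(E,E')=\int_SE^\vee E'\operatorname{td}_S$, and we write $\chi(E)=\chi(\cO_S,E)$. For a virtual bundle $U$ put
\[
\Eu(Ue^z)=\sum_{n\geq0}c_n(U)z^{\rk U-n}.
\]
This is multiplicative in $U$, and $\Eu(Ue^{-z})=(-1)^{\rk U}\Eu(U^\vee e^z)$. It also obeys a \emph{shift rule}: replacing $U$ by $Ue^a$ amounts to replacing $z$ by $z+a$ and expanding in powers of $a$. We have $Y(z)=\Eu(V^\vee e^z)$.

Let $\VV_\alpha$ be the space of linear forms on $\DD_\alpha$ that vanish on odd classes and in large degrees. Let $\fg_\alpha$ be the space of their restrictions to invariant integrands. Put $\VV=\bigoplus\VV_\alpha$ and $\fg=\bigoplus\fg_\alpha$, and let $\one\in\VV_0$ be evaluation at $E=0$. For $x_i\in\VV_{\alpha_i}$ define
\begin{multline*}
\langle x_1(a_1)\cdots x_l(a_l),\Phi\rangle\\
=\Big\langle x_1\otimes\dots\otimes x_l,\ \Phi\Big(\sum_iE_ie^{a_i}\Big)\prod_{i\neq j}\Eu\big(\chi(E_i,E_j)e^{a_j-a_i}\big)\Big\rangle .
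\end{multline*}
This is a rational function with poles only along $a_i=a_j$. It does not depend on the order of the factors.

Let $\ad x$ be the transpose of the operator that sends $\Phi$ to
\begin{equation}\label{eq:ad}
E\longmapsto\Big\langle x,\ \Res_z\Phi(E'e^z+E)\Eu\big(\chi(E',E)e^{-z}\big)\Eu\big(\chi(E,E')e^{z}\big)\Big\rangle,
\end{equation}
where $x$ acts on the variable $E'$. Thus $(\ad x)y=\Res_zx(z)y(0)$. Given a line bundle $L$, define $x\cdot y$ in the same way, with the extra factor $\Eu(\chi(E'\otimes L)e^z)^{-1}$ under the residue.

\begin{lemma}\label{lem:lie}
\begin{enumerate}[label=\arabic*)]
\item The operator $\ad x$ acts on $y_1(a_1)\cdots y_l(a_l)$ by the Leibniz rule.
\item The bracket $[x,y]=(\ad x)y$ makes $\fg$ a Lie algebra. Both $x\mapsto\ad x$ and $x\mapsto x\,\cdot$ are representations of $\fg$ on $\VV$.
\item If $\chi(\alpha\otimes L)>0$, then $x\mapsto x\cdot\one$ is injective on $\fg_\alpha$.
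\end{enumerate}
\end{lemma}

\begin{proof}
1) Applying $\ad x$ gives $\Res_zx(z)y_1(a_1)\cdots y_l(a_l)$. This is the sum of the residues at the points $z=a_i$. By the shift rule, the residue at $a_i$ is the product in which $y_i$ is replaced by $(\ad x)y_i$.

2) Replacing $E'$ by $E'e^a$ in \eqref{eq:ad} shifts $z$, and so does not change the residue. Hence both operators depend only on the image of $x$ in $\fg$. For invariant $\Phi$ the function $\langle x(a)y(a'),\Phi\rangle$ depends only on $a-a'$, which gives antisymmetry. Apply 1) to $y(a)y'(0)$ and take $\Res_a$. This gives $[\ad x,\ad y]=\ad[x,y]$. The same argument works for the dot action, because the extra factors are multiplicative and have poles only at $z=0$ and $a=0$.

3) Put $\lambda=\chi(\alpha\otimes L)$. If $\rk U=\lambda$, then $c_{\lambda-1}(Ue^z)=\lambda z^{\lambda-1}+\cdots$. So for invariant $\Phi$ we have $\langle x\cdot\one,\Phi\,c_{\lambda-1}(\chi(E\otimes L))\rangle=\lambda\langle x,\Phi\rangle$.
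\end{proof}

If $\alpha$ has rank $r>0$, each element of $\fg_\alpha$ has a unique lift to $\VV_\alpha$ that kills all multiples of $c_1(V)$. It is obtained by evaluating on $\Phi(Ee^{-c_1(V)/r})$. We call it the \emph{normalized} lift.

\subsection{Classes on the exceptional curve}
Pullback of families induces a map $p^*$ from functionals on $X$ to functionals on $\Xh$. Tensoring with $\cO(C)$ induces an automorphism $\tw$. Both preserve $\chi$, and hence products and brackets.

Let $e_m$ and $f_m$ be evaluation at the constant families $\cO_C(-m)$ and $-\cO_C(-m)$. Then $\tw e_m=e_{m+1}$ and $\tw f_m=f_{m+1}$. The operators $p^*$, $\tw$, $\ad e_m$ and $\ad f_m$ do not change $V$, so they preserve normalized lifts. We have
\begin{equation}\label{eq:table}
\begin{gathered}
\chi(p^*F,\cO_C(-m))=(1-m)V^\vee,\qquad \chi(\cO_C(-m),p^*F)=-mV,\\
\chi(\cO_C(-m),\cO_C(-m'))=1 .
\end{gathered}
\end{equation}
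The last equality shows that $e_m(z)e_{m'}(0)$ has no pole, so $[e_m,e_{m'}]=0$. From \eqref{eq:ad} and \eqref{eq:table} we also get
\begin{align}
\langle(\ad f_0)^jp^*x,\Phi\rangle&=\Big\langle x,\Res\frac{\prod_{a\neq b}(z_a-z_b)}{\prod_aY(z_a)}\,\Phi\Big(p^*F-\sum_a\cO_Ce^{z_a}\Big)\Big\rangle,\label{eq:f0}\\
\langle(\ad f_1)^jp^*x,\Phi\rangle&=(-1)^{rj}\Big\langle x,\Res\prod_{a\neq b}(z_a-z_b)\prod_aY(z_a)\notag\\
&\hspace{9em}\times\Phi\Big(p^*F-\sum_a\cO_C(-1)e^{z_a}\Big)\Big\rangle.\label{eq:f1}
\end{align}

\begin{lemma}[Reflection]\label{lem:reflection}
Let $x\in\VV_\alpha$ be a functional on $X$ of rank $r\geq1$. Then
\[
\tw p^*x=\exp(-\ad f_1)\exp(-\ad e_1)\exp(-\ad f_1)\,p^*x .
\]
\end{lemma}

\begin{proof}
We use the vertex operators of Frenkel and Kac \cite{FK}. Only the values of $\Phi$ on families $p^*F+U\cO_C(-1)$ enter the identity. Put
\[
N=V-2U,\qquad\pi_l=l!\ch_l(N),\qquad Y_N(z)=\Eu(N^\vee e^z).
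\]
We regard these values as polynomials $\varphi(N)$ in $\pi_1,\pi_2,\dots$ with coefficients in $\DD_\alpha$, and we take the direct sum over the ranks $\pi_0=r-2\rk U$. For $l\geq0$ define
\begin{align*}
\mathsf{E}_l\varphi(N)&=-(-1)^{(r+\pi_0)/2}\Res_zz^l\,\varphi(N-2e^z)\,Y_N(z)^{-1},\\
\mathsf{F}_l\varphi(N)&=(-1)^{(r+\pi_0)/2}\Res_zz^l\,\varphi(N+2e^z)\,Y_N(z).
\end{align*}
By \eqref{eq:table}, $\mathsf{E}_0$ and $\mathsf{F}_0$ are the transposes of $-\ad e_1$ and $\ad f_1$. They preserve $\deg\varphi+\pi_0^2/4$, where $\deg\pi_l=l$, so they are locally nilpotent.

Both $\mathsf{E}_l\mathsf{F}_{l'}\varphi$ and $\mathsf{F}_{l'}\mathsf{E}_l\varphi$ are double residues of
\[
\frac{z^lw^{l'}\,Y_N(w)}{(w-z)^2\,Y_N(z)}\,\varphi(N-2e^z+2e^w),
\]
expanded for $|w|>|z|$ and for $|z|>|w|$ respectively. Their difference is $\Res_z$ of the residue at $w=z$. Since $Y_N'/Y_N=\sum_{l\geq0}\pi_lz^{-l-1}$, we get $[\mathsf{E}_l,\mathsf{F}_{l'}]=\pi_{l+l'}$. Directly from the definitions,
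\[
[\pi_l,\mathsf{E}_{l'}]=2\mathsf{E}_{l+l'},\quad[\pi_l,\mathsf{F}_{l'}]=-2\mathsf{F}_{l+l'},\quad[\mathsf{E}_l,\mathsf{E}_{l'}]=[\mathsf{F}_l,\mathsf{F}_{l'}]=0 .
\]
These are the relations of $\mathfrak{sl}_2[z]$. So the Weyl element $\mathsf{W}=e^{-\mathsf{F}_0}e^{\mathsf{E}_0}e^{-\mathsf{F}_0}$ anticommutes with every $\pi_l$, $l\geq0$.

Let $1_{\pm r}$ be the constant function $1$ in rank $\pi_0=\pm r$. For degree reasons $\mathsf{F}_01_{-r}=0$. Hence $\mathsf{W}1_{-r}=\mathsf{E}_0^r1_{-r}/r!$. This has degree zero, and its value is
\[
\frac1{r!}\Res\frac{\prod_{a\neq b}(z_a-z_b)}{(z_1\cdots z_r)^r}=1 .
\]
Therefore $(\mathsf{W}\varphi)(N)=\varphi(-N)$ whenever $\rk N=r$. At $U=0$ we have $N=V$, and $-N$ corresponds to $U=V$. As $p^*F+V\cO_C(-1)=p^*F(C)$, this is the assertion.
\end{proof}

\section{Semistable perverse coherent sheaves}\label{sec:perverse}

\subsection{The categories of $m$-semistable sheaves}
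Fix $\mu\in\Q$. Let $\cA_X$ consist of $0$ and the torsion-free slope semistable sheaves of slope $\mu$ on $X$. For a torsion-free sheaf, membership in $\cA_X$ depends only on the restriction to $X\setminus\{o\}$. The objects of a given class form a bounded family \cite{HL}.

\begin{definition}
Let $E$ be a coherent sheaf on $\Xh$ that agrees with an object of $\cA_X$ away from $C$. We write $E\in\cA^\infty$ if $E$ is torsion-free. For $m\geq0$, we write $E\in\cA^m$ if
\[
\Hom(\cO_C(-m),E)=0\quad\text{and}\quad\Hom(E,\cO_C(-m-1))=0 .
\]
\end{definition}

Thus $\cA^\infty$ consists of the $p^*H$-semistable sheaves of slope $\mu$, and $\cA^m=\cA^0\otimes\cO(mC)$. All these categories are closed under direct sums and summands.

\begin{lemma}\label{lem:largem}
For a fixed class of positive rank and $m\gg0$, the categories $\cA^m$ and $\cA^\infty$ have the same objects of that class.
\end{lemma}

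\begin{proof}
Consider all $E'\in\cA^\infty$ with the given rank and the given $p_*c_1$. We have $\chi(E')\leq\chi(p_*E')$, which is bounded above by the Bogomolov inequality on $X$. It therefore suffices to show the following: if $E$ lies in exactly one of $\cA^m$ and $\cA^\infty$, then there is such an $E'$ with $\chi(E')\geq\chi(E)+m$.

If $E\in\cA^\infty\setminus\cA^m$, there is a surjection $E\to\cO_C(-n)$ with $n>m$. Take $E'$ to be its kernel.

If $E\in\cA^m\setminus\cA^\infty$, let $E_0\neq0$ be its torsion subsheaf. Since $\Hom(\cO_C(-m),E_0)=0$, we have $p_*E_0(-mC)=0$ and $c_1(E_0)=lC$ with $l\geq1$. Hence $\chi(E_0)+ml=\chi(E_0(-mC))\leq0$. Take $E'=E/E_0$.
\end{proof}

\subsection{Two derived Grassmannians}
The stack of coherent sheaves on a surface has a derived enhancement with tangent complex $R\Hom(E,E)[1]$. The determinant maps it to the derived Picard stack, and the differential of this map is the trace \cite{STV}. In positive rank the trace splits, so the map is quasi-smooth. We always work with its base change to the classical Picard stack. This is a quasi-smooth derived stack with the same classical truncation, and its tangent class is $p_g-\chi(E,E)$.

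Let $\mathbf{M}_X(c)$ and $\mathbf{M}^0(\widehat c)$ be the substacks of objects of $\cA_X$ and $\cA^0$. On $\mathbf{M}_X(c)$, the class $V$ is represented by the derived restriction of $F$ to $o$. This is a perfect complex in degrees $[-1,0]$.

\begin{proposition}[{cf.\ \cite[Theorem 4.1]{NY2}}]\label{prop:grass}
The substacks $\mathbf{M}^0(\widehat c)$ are open, and they have the following two descriptions.
\begin{enumerate}[label=\arabic*)]
\item The map $E\mapsto F=Rp_*E(C)$ identifies $\mathbf{M}^0(p^*c-j\cO_C)$ with the derived Grassmannian of rank $j$ quotients $V\to W$ over $\mathbf{M}_X(c)$. In $K$-theory $E=p^*F-W\cO_C$.
\item The map $E\mapsto F'=Rp_*E$ identifies $\mathbf{M}^0(p^*c'-j\cO_C(-1))$ with the derived Grassmannian over $\mathbf{M}_X(c')$ of maps $W\to V[-1]$ from a rank $j$ bundle that are injective on $H^0$ at every point. In $K$-theory $E=p^*F'-W\cO_C(-1)$.
\end{enumerate}
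In particular these stacks are of finite type, and they are empty for $j<0$.
\end{proposition}

\begin{proof}
Orlov's semiorthogonal decompositions \cite{Orl} hold over any derived base. They give, for every perfect complex $E$, functorial triangles
\[
\text{(I)}\quad E\to Lp^*F\to W\otimes\cO_C,\qquad\qquad\text{(II)}\quad W\otimes\cO_C(-1)\to Lp^*F'\to E .
\]
The complex $W$ is the same in both, since either triangle gives $R\Hom(E,\cO_C(-1))\simeq W^\vee[-1]$. We have
\[
R\Hom(Lp^*F,\cO_C)=(F|_o)^\vee,\qquad R\Hom(\cO_C(-1),Lp^*F')\simeq F'|_o[-1].
\]
So the derived stack of complexes $E$ is equivalent to that of triples $(F,W,F|_o\to W)$, and also to that of triples $(F',W,W\to F'|_o[-1])$.

If $W$ is a bundle of rank $j$, then $\det E=p^*\det F\otimes\cO(-jC)$ functorially, and likewise for $F'$. The map $p^*(-)\otimes\cO(-jC)$ is an open embedding of derived Picard stacks. Hence the equivalences survive our base change.

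It remains to compare conditions on $\C$-points. Semistability is tested away from $o$, so it suffices to show that the following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item $E$ is a sheaf, $\Hom(E,\cO_C(-1))=0$, and $p_*E$ is torsion-free.
\item $F'$ is a torsion-free sheaf, $W$ lies in degree zero, and $W\to\Hom(\cO_C(-1),p^*F')$ is injective.
\item $F$ is a torsion-free sheaf, $W$ lies in degree zero, and $F\to W\otimes\cO_o$ is surjective.
\end{enumerate}
We use that $Lp^*=p^*$ on torsion-free sheaves, and that (I) pushes forward to a triangle $F'\to F\to W\otimes\cO_o$.

Assume (a). By \cite[Proposition 3.1]{KT}, we have $R^1p_*E=0$, and $p^*p_*E\to E$ is surjective with kernel a sum of copies of $\cO_C(-1)$. This gives (b). It follows that $F$ is a sheaf that surjects onto $W\otimes\cO_o$. Moreover $\Hom(\cO_o,F)=\Hom(\cO_C(1),E)$. This vanishes, because $\cO_C(1)$ is a quotient of $\cO_C^{\oplus2}$ and $\Hom(\cO_C,E)=\Hom(\cO_o,F')=0$. So (c) holds.

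Assume (b). The image of $W\otimes\cO_C(-1)$ in $p^*F'$ is a sheaf on $C$ without sections, since $\Hom(\cO_C,p^*F')=0$. It is therefore a sum of copies of $\cO_C(-1)$. The kernel is then $W_0\otimes\cO_C(-1)$ for a subspace $W_0\subset W$, and $W_0=0$ by assumption. So $E$ is a quotient sheaf of $p^*F'$, and (a) follows.

Assume (c). Then $E$ is a sheaf by (I), the sheaf $F'\subset F$ is torsion-free, and $\Hom(E,\cO_C(-1))=H^0(W^\vee[-1])=0$. This is (a).
\end{proof}

\begin{lemma}\label{lem:push}
Let $P$ be a projective scheme with a quasi-smooth enhancement that maps to $\mathbf{M}_X$. Let $g:\mathrm{Gr}\to P$ be the pullback of one of the two Grassmannians. For a symmetric polynomial $\varphi$ in the Chern roots $z_a$ of $W$,
\[
g_*\big(\varphi\cap[\mathrm{Gr}]^{\vir}\big)=\frac1{j!}\Res\Big(\varphi\prod_{a\neq b}(z_a-z_b)\prod_a\omega(z_a)\Big)\cap[P]^{\vir},
\]
where $\omega=1/Y$ in case 1) and $\omega=-(-1)^rY$ in case 2).
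\end{lemma}

\begin{proof}
By \cite[Theorem 4.8]{Man}, $[\mathrm{Gr}]^{\vir}$ is the virtual pullback of $[P]^{\vir}$. On $P$ choose a locally free resolution $V_1\to V_0$ of $V$. In case 1), $\mathrm{Gr}$ with its relative obstruction theory is the zero locus of a section of $V_1^\vee\otimes W$ on the bundle of quotients of $V_0$. In case 2) it is the zero locus of a section of $W^\vee\otimes V_0$ on the bundle of subspaces of $V_1$.

By the fixed point formula, pushforward along these two smooth bundles is given by the stated residue with $\omega=\Eu(V_0^\vee e^z)^{-1}$ and $\omega=-\Eu(V_1e^{-z})^{-1}$ respectively. Now multiply by the Euler class of $V_1^\vee\otimes W$ or of $W^\vee\otimes V_0$.
\end{proof}

\section{Master space and invariants of semistable sheaves}\label{sec:master}

We follow the method of Mochizuki \cite[\S7.3]{Moc} and Joyce \cite{Joy}. We include proofs, since $p^*H$ is not ample and objects of $\cA^m$ may have torsion.

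\subsection{Stable pairs}
Let $\cA$ be one of $\cA_X$, $\cA^m$, $\cA^\infty$. Its nonzero objects have positive rank. Write $\beta\preceq\alpha$ if both $\beta$ and $\alpha-\beta$ are classes of objects of $\cA$. The objects of class $\alpha$ are bounded by \S\ref{sec:perverse}, so there are finitely many such $\beta$.

A \emph{framing} for $\cA_X$ or $\cA^\infty$ is any line bundle. A framing for $\cA^m$ is a line bundle of the form $p^*L(-mC)$ or $p^*L((1-m)C)$. Given a framing $L$, put $\Gamma(E)=H^0(E\otimes L)$ and $\lambda(\beta)=\chi(\beta\otimes L)$. We call $L$ \emph{admissible} for $\alpha$ if $H^{>0}(E\otimes L)=0$ and $\lambda(\beta)>0$ for all $E\in\cA$ of class $0\neq\beta\preceq\alpha$. Admissible framings exist by Serre vanishing and Proposition \ref{prop:grass}.

\begin{definition}
Let $L_1,\dots,L_n$ be admissible framings. A tuple $(E,s_1,\dots,s_n)$ with $E\in\cA$ and $s_i\in H^0(E\otimes L_i)$ is \emph{stable} if there is no subsheaf $E'$ with $\rk E'<\rk E$ and $\deg E'=\mu\rk E'$ through which all the $s_i$ factor.
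\end{definition}

One may take $E'$ saturated. So stability depends only on the lines spanned by the $s_i$ at the generic point. The stable tuples form an open substack of a vector bundle over the moduli stack, and so they carry a perfect obstruction theory.

\begin{lemma}\label{lem:proj}
The stable tuples of class $\alpha$ form a projective scheme.
\end{lemma}

\begin{proof}
Consider first $\cA_X$. We use the moduli spaces of nonzero maps $s:\bigoplus L_i^{-1}\to E$ constructed in \cite{Wan}, \cite{Lin}. For a positive polynomial $\delta$, such a map is $\delta$-semistable if $E$ is torsion-free and, for $l\gg0$,
\[
\frac{\chi(E'(lH))+\iota(E')\delta(l)}{\rk E'}\leq\frac{\chi(E(lH))+\delta(l)}{\rk E}\qquad(0\neq E'\subsetneq E).
\]
Here $\iota(E')$ is $1$ if $s$ factors through $E'$, and $0$ otherwise. There is a projective moduli space of $\delta$-semistable maps, which is fine if equality never occurs. Take $\delta(l)=\eta l$ with $0<\eta<1/r$, where $r=\rk E$. Since $\deg E'-\mu\rk E'\in\frac1r\Z$, the condition says exactly that $E\in\cA_X$ and the tuple is stable. Equality does not occur.

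For $\cA^0$, choose $L$ on $X$ so ample that $p^*L(C)$ is admissible and $L$ contains the line bundles underlying the $L_i$. The induced maps $H^0(E\otimes L_i)\to H^0(F\otimes L)$ are injective, because $F'\subset F$ are torsion-free. So our stack is closed in the one whose framings all equal $p^*L(C)$. By Proposition \ref{prop:grass}, the latter is a Grassmannian over a space of stable tuples on $X$.

The case of $\cA^m$ follows by twisting. For $\cA^\infty$, use Lemma \ref{lem:largem} and embed each $L_i$ in some $p^*L((1-m)C)$. The maps on sections are injective because $E$ is torsion-free.
\end{proof}

\subsection{Construction of the invariants}
Let $\epsilon=1$ if $p_g=0$. If $p_g>0$, let $\epsilon$ be a variable with $\epsilon^2=0$. Fix $\alpha$ and an admissible framing $L$, and discard all terms whose class is not $\preceq\alpha$. Let $P_\beta$ be the space of stable pairs $(E,s)$ of class $\beta$. Define functionals
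\[
\mathsf{P}=\one+\epsilon\sum_{\beta\neq0}[P_\beta]^{\vir},\qquad
\Upsilon=\epsilon\sum_{\beta\neq0}c_{\lambda(\beta)-1}(\Gamma(E))\cap[P_\beta]^{\vir}.
\]

\begin{proposition}\label{prop:inv}
There are unique elements $M_\beta\in\fg_\beta$, indexed by the classes of nonzero objects of $\cA$, with the following property. For every $\alpha$ and every admissible $L$, the sum $M=\sum M_\beta$ satisfies
\begin{equation}\label{eq:JS}
\mathsf{P}=\exp(\epsilon M)\cdot\one .
\end{equation}
\end{proposition}

\begin{proof}
Uniqueness follows from Lemma \ref{lem:lie} 3) by induction on the rank.

For existence, take two admissible framings $L_1,L_2$, and mark the associated objects with the indices $1,2$. Let $\mathcal{Z}$ be the space of stable triples $(E,s_1,s_2)$ of class $\alpha$, with $\C^*$ scaling $s_2$. We choose the equivariant parameter $z$ so that
\[
T^{\vir}_{\mathcal{Z}}=p_g-\chi(E,E)+\Gamma_1(E)+\Gamma_2(E)e^{-z}.
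\]

On the fixed scheme, $E$ splits into weight spaces. By stability, only the two that contain the sections can be nonzero. So $E=E_1\oplus E_2e^z$, and each $(E_i,s_i)$ is stable or zero. Conversely, such a sum is stable. Indeed, suppose that $E'$ has degree $\mu\rk E'$ and contains both sections. By semistability the same degree equality holds for $E'\cap E_i$, which therefore has full rank in $E_i$. Thus the fixed scheme is
\[
\coprod_{\beta\preceq\alpha}P_{1,\alpha-\beta}\times P_{2,\beta},
\]
and its virtual normal bundle is
\[
-\chi(E_1,E_2)e^z-\chi(E_2,E_1)e^{-z}+\Gamma_1(E_2)e^z+\Gamma_2(E_1)e^{-z}.
\]

The virtual class of a projective scheme depends only on the $K$-theory class of its obstruction theory \cite[Theorem 4.6]{Sie}. If $\beta\neq0,\alpha$, the fixed part of $T^{\vir}_{\mathcal{Z}}$ is the class of the product obstruction theory with an additional trivial obstruction bundle of rank $p_g$. So the virtual class of this component is the product class if $p_g=0$, and zero otherwise. For $\beta=0,\alpha$ it is the usual class.

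Apply virtual localization \cite{GP}, \cite{CKL} to $\Phi(E)\,c_{\lambda_2(\alpha)-1}(\Gamma_2(E)e^{-z})$. The integral over $\mathcal{Z}$ is a polynomial in $z$, so the residues of the fixed contributions sum to zero. The component $\beta=0$ contributes $-\lambda_2(\alpha)\int_{[P_{1,\alpha}]^{\vir}}\Phi$. For $\beta\neq0$, the section $s_2$ of $\Gamma_2(E_2)$ vanishes nowhere. Hence the inserted Chern class restricts to
\[
\Eu(\Gamma_2(E_1)e^{-z})\,c_{\lambda_2(\beta)-1}(\Gamma_2(E_2)),
\]
and the first factor cancels the last summand of the normal bundle. Let $\partial_2$ be multiplication by $\lambda_2(\beta)$ in class $\beta$. We obtain
\begin{equation}\label{eq:ode}
\partial_2\mathsf{P}_1=\Upsilon_2\cdot\mathsf{P}_1,
\end{equation}
where the dot refers to $L_1$.

Define $M$ by induction on the rank from the equation
\begin{equation}\label{eq:joyce}
\Upsilon_2=\sum_{n\geq1}\frac{\epsilon^n}{n!}(\ad M)^{n-1}(\partial_2M)
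\end{equation}
in $\fg$. By the formula for the derivative of an exponential, $\exp(\epsilon M)\cdot\one$ solves \eqref{eq:ode}. A solution of \eqref{eq:ode} is determined by its term $\one$ of class zero. So \eqref{eq:JS} holds for $L_1$. Since $L_1$ and $L_2$ were arbitrary, uniqueness shows that $M$ is independent of all choices.
\end{proof}

Equation \eqref{eq:joyce} is Joyce's definition of the invariants \cite[Chapters 5 and 7]{Joy}. If all sheaves of class $\alpha$ are stable, then $P_\alpha$ is a bundle of projective spaces $\mathbb{P}^{\lambda(\alpha)-1}$ over their moduli space, and $M_\alpha$ is the virtual class of that space.

We put $M_\beta=0$ for classes without objects. We write $M$, $M^m$ and $M^\infty$ for the formal sums of the invariants of $\cA_X$, $\cA^m$ and $\cA^\infty$. The integrals of the introduction are the normalized lifts of the components of $M$ and $M^\infty$. By construction $M^m=\tw^mM^0$. By Lemma \ref{lem:largem}, $M^m$ and $M^\infty$ agree in any given class for $m\gg0$.

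\section{Proofs of Theorems \ref{th:main} and \ref{th:sw}}\label{sec:proofs1}

\subsection{Wall-crossing for semistable sheaves}

\begin{proposition}\label{prop:M0}
We have $M^0=\exp(\ad f_0)\,p^*M=\exp(-\ad f_1)\,p^*M$.
\end{proposition}

\begin{proof}
Fix a class $\alpha$ on $X$, an admissible $L$, and $j\geq0$. We work with the classes $p^*\beta-i\cO_C$ for $\beta\preceq\alpha$ and $0\leq i\leq j$, and with the framing $p^*L(C)$. In the notation of Proposition \ref{prop:grass} we have $R\Gamma(E\otimes p^*L(C))=R\Gamma(F\otimes L)$. So this framing is admissible, and the spaces of stable pairs for $\cA^0$ are the Grassmannians of type 1) over those for $\cA_X$.

Since $\chi(\cO_C(C))=0$, the dot action of $f_0$ equals $\ad f_0$. In particular $f_0\cdot\one=0$. Also $p^*$ intertwines the dot actions of $L$ and $p^*L(C)$. Let $\mathsf{P}^0$ be the pair functional of $\cA^0$. Lemma \ref{lem:push} and \eqref{eq:f0} give
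\[
\mathsf{P}^0=\exp(f_0)\cdot p^*\mathsf{P}=\exp(f_0)\exp(\epsilon p^*M)\cdot\one=\exp\big(\epsilon\exp(\ad f_0)p^*M\big)\cdot\one .
\]
On the other hand $\mathsf{P}^0=\exp(\epsilon M^0)\cdot\one$. This also holds in the classes without objects, where both sides vanish. Lemma \ref{lem:lie} 3) and induction on the rank now give the first equality.

For the second, argue in the same way with the classes $p^*\beta-i\cO_C(-1)$, the framing $p^*L$, the Grassmannians of type 2), and \eqref{eq:f1}. This time we use $\chi(\cO_C(-1))=0$.
\end{proof}

The next statement extends the wall-crossing formula \cite[Theorem 1.1]{KT}, for tautological integrands, to arbitrary Chern classes.

\begin{proposition}\label{prop:wall}
We have $M^{m+1}=\exp(-\ad e_{m+1})M^m$ for all $m\geq0$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:M0} and Lemma \ref{lem:reflection},
\[
M^1=\tw M^0=\exp(\ad f_1)\tw p^*M=\exp(-\ad e_1)\exp(-\ad f_1)p^*M .
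\]
The right side is $\exp(-\ad e_1)M^0$. Now apply $\tw^m$.
\end{proof}

\subsection{Proof of Theorem \ref{th:main} (Closed blowup formula)}
Let $\mu$ be the slope of $c$. The $e_m$ commute, so Propositions \ref{prop:M0} and \ref{prop:wall} give
\begin{equation}\label{eq:main}
M^\infty=\exp\Big(-\sum_{m\geq1}\ad e_m\Big)\exp(\ad f_0)\,p^*M .
\end{equation}
The terms of class $p^*c-k\cO_C$ are
\[
\frac{(-1)^i}{i!\,j!}\ad e_{m_1}\cdots\ad e_{m_i}(\ad f_0)^j\,p^*M_{c+|m|\pt},\qquad j-i=k .
\]
By the Bogomolov inequality only finitely many of them are nonzero.

We evaluate such a term using \eqref{eq:ad} and \eqref{eq:table}. Attach variables $z_a$ to the $f_0$ and $w_b$ to the $e_{m_b}$. The operators $\ad f_0$ contribute the kernel in \eqref{eq:f0}. The class $\cO_C(-m_b)e^{w_b}$ contributes the following factors:
\begin{itemize}
\item $(-1)^{rm_b}Y(w_b)^{1-2m_b}$ from its pairing with $p^*F$;
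\item $-(w_b-z_a)^{-2}$, expanded in $z_a/w_b$, from its pairing with $-\cO_Ce^{z_a}$;
\item $-(w_b-w_{b'})^2$ for each $b'>b$.
\end{itemize}
The product of the kernels is $K_m$ up to sign. Including $(-1)^i$, the exponent of $-1$ is
\[
r|m|+\binom j2+\binom i2+ij+i=r|m|+\binom{k+2i}2+i\equiv r|m|+\binom k2\pmod 2 .
\]
This proves the theorem.\qed

\subsection{Proof of Theorem \ref{th:sw} (Seiberg--Witten relation)}
The part of Proposition \ref{prop:M0} with $c_1\cdot C=1$ reads
\begin{equation}\label{eq:hecke}
(\ad f_0+\ad f_1)\,p^*M=0 .
\end{equation}
Evaluate it in the class $p^*c-\cO_C(-1)$ on the integrand
\[
\Phi(E)=\Psi\big(Rp_*E,\ c_1(\chi(E,\cO_C(-1)))\big).
\]
By \eqref{eq:table}, we have
\begin{align*}
\Phi(p^*F-\cO_C(-1)e^z)&=\Psi(F,z),\\
\Phi(p^*F-\cO_Ce^z)&=\Psi(F-\pt e^z,z).
\end{align*}
The theorem now follows from \eqref{eq:f0} and \eqref{eq:f1} with $j=1$.\qed

\section{Proofs of Theorems \ref{th:structure} and \ref{th:theta}}\label{sec:proofs2}

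\subsection{Proof of Theorem \ref{th:structure} (Explicit structure theorem)}
Give $u_i$ weight $i$ and $q$ weight $2r+1$. Let $\mathcal{R}$ be the completion of $\Q[q,u_2,u_3,\dots]$ with respect to weight. The linear form
\[
I\Big(\sum_nq^n\Xi_n\Big)=\sum_n\int_{M_X(c+n\pt)}\Phi\cdot\Xi_n
\]
on $\mathcal{R}$ vanishes in large weight. By Theorem \ref{th:main} and locality, the left side of \eqref{eq:KT} is $I(\widetilde\Omega)$. Here $\widetilde\Omega\in\mathcal{R}$ is the series in Theorem \ref{th:structure}, with all $u_i$ kept as variables.

Apply Theorem \ref{th:sw} to the classes $c+n\pt$ and to $\Psi=z^l\Phi\,\Xi$, where $\Xi$ is a polynomial in the $u_i$. It shows that $I$ vanishes on the closed ideal generated by the coefficients of the negative powers of $z$ in \eqref{eq:curveR}.

The coefficient of $z^{-n}$ in $R(V,0,-e^z)/Y(z)$ has weight at least $n-r$. So the coefficient of $z^{-n}$ in \eqref{eq:curveR} is $u_{r+n}$ plus terms of higher weight. Hence the quotient of $\mathcal{R}$ by this ideal is $\Q[[q,u_2,\dots,u_r]]$. The image of $\widetilde\Omega$ in the quotient is $\sum\Omega_nq^n$.\qed

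\begin{proof}[Proof of Corollary \ref{cor:chiy}]
The integrands $\Phi=\Theta_y(T^{\vir})$ and $\Phi\Psi$ are local, with the same series $R$. Let $\Omega=\sum\Omega_nq^n$, and put $q=x^{2r}$. We have $\vd(p^*c-k\cO_C)=\vd(c)+k(r-k)$, so it suffices to show that $\Omega=x^{-k(r-k)}\mathsf{Y}_k$. We test this on a toric surface, following the method of \cite{GNY}.

Let $X=\mathbb{P}^2$, let $o$ be a torus fixed point, and let $\mu=0$. Let $h$ and $\widehat h$ be the normalized rank one parts of $M$ and $M^\infty$. They are integration over Hilbert schemes of points, with universal sheaves $\mathcal{I}$ and $\mathcal{I}(-lC)$ for $l\in\Z$. For variables with $a_1+\dots+a_r=0$, put
\[
Z=h(a_1)\cdots h(a_r),\qquad\widehat Z=\widehat h(a_1)\cdots\widehat h(a_r).
\]
These are normalized functionals of rank $r$, with values in series of homogeneous rational functions of $a$.

By Lemma \ref{lem:lie} 1), the identities \eqref{eq:main} and \eqref{eq:hecke} for $(h,\widehat h)$ imply the same identities for $(Z,\widehat Z)$. Theorem \ref{th:structure} was a formal consequence of these two identities. Weighting classes by $x^{\vd}$, we therefore get
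\[
\langle\widehat Z_k,\Phi\rangle=x^{k(r-k)}\langle Z,\Phi\,\Omega\rangle,
\]
where $\widehat Z_k$ is the part of $\widehat Z$ with $c_1=-kC$.

Now localize with respect to the torus of $\mathbb{P}^2$. The fixed points are the sums $E=\bigoplus\mathcal{I}_i(-k_iC)e^{a_i}$ with monomial ideals $\mathcal{I}_i$. Put $E_0=\bigoplus\cO e^{a_i}$. On $X$, the class $\chi(E_0,E_0)-\chi(E,E)$ is a sum of three tangent spaces of moduli of framed sheaves on $\mathbb{P}^2$, one for each fixed point of $X$. On $\Xh$, the summand at $o$ is replaced by a tangent space of the moduli of framed sheaves on the blowup \cite[\S\S2--3]{NY1}.

So the equivariant versions of $\langle Z,\Phi\rangle$ and $\langle\widehat Z_k,\Phi\rangle$ are each the contribution of $E_0$ times three framed $\chi_y$-series, and they differ only in the factor at $o$. The Main Theorem of \cite{KLT}, in the framed case, says that the ratio of the two factors at $o$ is $\mathsf{Y}_k$. In the nonequivariant limit we obtain
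\[
\big\langle Z,\ \Phi\cdot(\Omega-x^{-k(r-k)}\mathsf{Y}_k)\big\rangle=0 .
\]
Suppose that the difference in parentheses is nonzero, with lowest coefficient $\Xi(u_2,\dots,u_r)$. The lowest term of the left side comes from $E_0$. It is a nonzero factor times the value of $\Xi$ at $Y=\prod(z-a_i)$. There $u_2,\dots,u_r$ are algebraically independent and homogeneous, so this value is nonzero. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{th:theta} (Theta function formula)}

\paragraph{The function $\tau$.}
Let $Q\in\C[z]$ be monic of degree $2r$ with distinct roots. Let $\Sigma$ be the compact curve $v^2=Q(z)$, of genus $r-1$. It has two points $\infty_\pm$, at which $v\sim\pm z^r$. When we regard $v$ as a Laurent series, we mean its expansion at $\infty_+$.

For $l\geq0$ let $\rho_l$ be the function $z^lv$ minus the polynomial part of its expansion at $\infty_+$. It vanishes at $\infty_+$. Its only pole is at $\infty_-$, where $\rho_l\sim-2z^{r+l}$. The functions regular away from $\infty_\pm$ form the ring $\C[z]\oplus\C[z]v$. Hence, for all $j\geq0$,
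\begin{equation}\label{eq:basis}
\rho_0,\dots,\rho_{j-1}\ \text{ is a basis of }\ H^0\big(\cO_\Sigma((r+j-1)\infty_--\infty_+)\big).
\end{equation}

Choose a symplectic homology basis, and lifts of $\infty_\pm$ to the universal cover. Let $\theta$ be the Riemann theta function, $\mathcal{E}$ the prime form, and $\mathsf{A}$ the Abel map based at $\infty_-$; see \cite{Fay}. For $r=1$ we put $\theta=1$. Identify divisor classes of degree $r-2$ with points of the Jacobian in such a way that $\theta$ vanishes exactly on the effective ones. Let $\zeta\in\C^{r-1}$ represent $(r-1)\infty_--\infty_+$. By \eqref{eq:basis} with $j=0$ we have $\theta(\zeta)\neq0$. Put
\[
\mathsf{K}(x,x')=\mathrm{const}\cdot\frac{\mathcal{E}(x,x')}{\mathcal{E}(x,\infty_-)\,\mathcal{E}(x',\infty_-)},\qquad
\mathsf{f}(x)=\frac{\rho_0(x)\,\theta(\zeta)}{\theta(\zeta-\mathsf{A}(x))},
\]
where the constant is fixed by $\mathsf{K}(x,x')\sim z(x')$ as $x'\to\infty_-$. By Riemann's theorem, the zero divisor of $\theta(\zeta-\mathsf{A}(x))$ is the unique member of $|r\infty_--\infty_+|$. So $\mathsf{f}$ has divisor $\infty_+-r\infty_-$.

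Use the coordinate $\xi=1/z$ near $\infty_+$, and set
\[
\kappa(\xi,\xi')=\log\frac{\mathsf{K}(x,x')}{\xi'-\xi},\qquad\phi(\xi)=\log\frac{\mathsf{f}(x)}{\xi}-\frac12\kappa(\xi,\xi).
\]
These functions are holomorphic at the origin, and $\kappa$ is symmetric. For $j\in\Z$ and $h=h(0)\exp(\sum_{n\geq1}h_nz^n)$, let $\ell$ be the linear form on power series in $\xi$ given by $\ell(1)=j$ and $\ell(\xi^n)=nh_n$. We define
\begin{equation}\label{eq:tau}
\tau_j(h)=h(0)^j\exp\Big(\frac12(\ell\otimes\ell)(\kappa)+\ell(\phi)\Big)\frac{\theta(\zeta-\ell(\mathsf{A}))}{\theta(\zeta)} .
\end{equation}
The branches of the logarithms do not matter. All these data depend holomorphically on $Q$. So they extend by Taylor expansion to formal deformations of $Q$.

\paragraph{Hankel determinants.}
For a Laurent series $f$ and $j\geq0$, put
\[
\mathsf{D}_j(f)=\det\big(\Res_zz^{a+b}f\big)_{0\leq a,b<j}=\frac1{j!}\Res\Delta(z)^2\prod_af(z_a).
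\]

\begin{lemma}\label{lem:hankel}
Give $h_n$ weight $n$. The power series $\mathsf{D}_j(vh)$ and $\tau_j(h)$ in $h_1,h_2,\dots$ agree in all weights $\leq j$.
\end{lemma}

\begin{proof}
We first prove a version of Fay's determinant identity \cite[Chapter II]{Fay}:
\begin{equation}\label{eq:fay}
\det\big(\rho_{l-1}(x_i)\big)_{1\leq l,i\leq j}=\frac{\theta(\zeta-\sum_i\mathsf{A}(x_i))}{\theta(\zeta)}\prod_{i<l}\mathsf{K}(x_i,x_l)\prod_i\mathsf{f}(x_i).
\end{equation}
We use induction on $j$, and regard both sides as functions of $x_j$. The right side is single-valued, since the multipliers of the theta functions and of the prime forms cancel. So both sides lie in the space \eqref{eq:basis}, and both vanish at $x_1,\dots,x_{j-1}$. By induction they have the same leading coefficient at $\infty_-$. Their difference is thus a combination of $\rho_0,\dots,\rho_{j-2}$ that vanishes at $j-1$ general points. It is therefore zero.

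Now take the $x_i$ near $\infty_+$, with coordinates $\xi_i$, and let $h=\prod_{i=1}^j(1-\xi_iz)^{-1}$. We have $\Res_zz^lv/(1-\xi_iz)=\rho_l(x_i)/\xi_i$. So the Cauchy determinant gives
\[
\mathsf{D}_j(vh)=\frac{\det(\rho_{l-1}(x_i))}{\prod_i\xi_i\,\prod_{i<l}(\xi_l-\xi_i)} .
\]
For this $h$, the form $\ell$ is the sum of the evaluations at the $\xi_i$. Hence \eqref{eq:fay} says that $\mathsf{D}_j(vh)=\tau_j(h)$. The power sums $nh_n=\sum_i\xi_i^n$ with $n\leq j$ are algebraically independent, and the lemma follows.
\end{proof}

\paragraph{The blowup operator as a determinant.}
Let $\Lambda=\Q[q^{\pm1},u_2,u_3,\dots][[s,t]]$, where $s_n$ and $t_n$ have weight $n$. We identify all the algebras $\DD_\alpha$ on $\Xh$ through their generators. For $B=\sum q^nB_n\in\Lambda$ put
\[
\langle B\rangle=\sum_n\int_{M_X(c+n\pt)}(B_n\Phi)(p^*F).
\]
Fix $d\geq\deg\Phi$. Terms of weight $>d$ annihilate $\Phi$, and from now on we work modulo these terms.

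Let $J$ be the ideal generated by the coefficients of the negative powers of $z$ in $Y+T/Y$. By Theorem \ref{th:sw} we have $\langle J\rangle=0$. Modulo $t$, the coefficient of $z^{-n}$ is $u_{r+n}$ plus a polynomial in $q$ and earlier $u_i$. So
\[
\Lambda/J=\Q[q^{\pm1},u_2,\dots,u_r][[s,t]] .
\]
Modulo $J$, the series $Y+T/Y$ is a polynomial in $z$. Weierstrass factorization of $(Y+T/Y)^2-4T$ then gives \eqref{eq:weier}.

Put $T_0=(-1)^rT$. For a series $h$ as above, write $h[V]=h(0)^r\exp(\sum_nn!\,h_n\ch_n(V))$. We have
\[
p^*F(mC)=p^*F+V\big(m\cO_C-\tbinom{m+1}2\pt\big).
\]
So the equality $M^m=\tw^m\exp(\ad f_0)p^*M$ and \eqref{eq:f0} give, for $m\gg0$ and $j=k+mr$,
\begin{equation}\label{eq:Bm}
\begin{gathered}
\int_{M_{\Xh}(p^*c-k\cO_C)}\Phi=\langle B^{(m)}\rangle,\\
B^{(m)}=(-1)^{\binom j2}\,G[V]^{-m}\,T_0[V]^{\binom{m+1}2}\,\mathsf{D}_j\big(GT_0^{-m}/Y\big).
\end{gathered}
\end{equation}

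\begin{lemma}\label{lem:stable}
For $m\gg0$ we have $B^{(m+1)}\equiv B^{(m)}$ modulo $J$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:reflection}, we have the identity of operators
\[
\tw^{m+1}\exp(\ad f_0)p^*=\exp(-\ad e_{m+1})\tw^m\exp(-\ad f_1)p^* .
\]
In the class $p^*c-k\cO_C$, the transpose of $\ad e_{m+1}$ lowers degrees by $(2m+1)r+2k+1$. So for $m\gg0$ it annihilates all integrands of degree $\leq d$.

Let $B'$ be $B^{(m)}$ with $1/Y$ replaced by $-Y/T$ in the determinant. By \eqref{eq:f1}, we conclude that $(B^{(m+1)}\Phi')(p^*F)=(B'\Phi')(p^*F)$ for all integrands $\Phi'$ of degree $\leq d$. The $s_n,t_n$ are linearly independent constant vector fields in the generators $\ch_i/[C]$ and $\ch_i/[\Xh]$. The $u_i$ are algebraically independent of these generators. Hence $B^{(m+1)}=B'$.

Finally, corresponding entries of the determinants in $B^{(m)}$ and $B'$ differ by $\Res z^{a+b}GT_0^{-m}T^{-1}(Y+T/Y)$, which lies in $J$.
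\end{proof}

\begin{proof}[Proof of Theorem \ref{th:theta}]
We must identify the stable value of $B^{(m)}$ in $\Lambda/J$ with $\mathsf{B}_k$. Specialize $q\neq0$ and $u_2,\dots,u_r$ to complex numbers for which $Q|_{t=0}$ has distinct roots. We then work over the Artinian ring $\mathcal{S}=\C[[s,t]]/(\text{weight}>d)$.

By \eqref{eq:weier}, $1/Y$ differs from $-bv/2T$ by a polynomial. So the determinant in \eqref{eq:Bm} equals $\mathsf{D}_j(vgT_0^{-m})$, where $g=-bG/2T$ is a unit of $\mathcal{S}[z]$. For $h=gT_0^{-m}$, the coefficients $h_n$ lie in the maximal ideal of $\mathcal{S}$, and they vanish beyond a bound that is independent of $m$. Lemma \ref{lem:hankel} therefore gives $B^{(m)}=\mathsf{B}(m)$ for $m\gg0$, where
\[
\mathsf{B}(m)=(-1)^{\binom{k+mr}2}\,G[V]^{-m}\,T_0[V]^{\binom{m+1}2}\,\tau_{k+mr}\big(gT_0^{-m}\big).
\]
This expression is defined for all integers $m$, and $\mathsf{B}(0)=\mathsf{B}_k$. It remains to show that it is independent of $m$.

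The linear form that enters $\mathsf{B}(m)$ is $\ell+m\ell'$, where $\ell$ belongs to $(k,g)$ and $\ell'$ to $(r,1/T)$. We claim that $\ell'(\mathsf{A})$ lies in the period lattice. Consider the function
\[
T/Y=\tfrac12\big((Y+T/Y)-bv\big)
\]
on $\Sigma\setminus\{\infty_\pm\}$. It is a unit, because its product with its conjugate is $T$. So $\eta=d\log(T/Y)$ is regular there, and its periods lie in $2\pi i\Z$. At $\infty_+$, the polar part of $\eta$ is $d\log(\xi^rT)$. At $\infty_-$, where $\mathsf{A}$ vanishes, $\eta$ has a simple pole. Hence the sum of the residues of $\mathsf{A}\eta$ is $\ell'(\mathsf{A})$. The Riemann bilinear relations hold identically in the parameters, and so they hold over $\mathcal{S}$. They show that this sum is a period, as claimed.

By the quasi-periodicity of $\theta$, we conclude that
\[
\mathsf{B}(m)=\gamma_1^{m}\,\gamma_2^{\binom m2}\,\mathsf{B}(0)
\]
for some units $\gamma_1,\gamma_2\in\mathcal{S}$. Lemma \ref{lem:stable} gives $\gamma_1\gamma_2^m\mathsf{B}(0)=\mathsf{B}(0)$ for all large $m$. Comparing two consecutive values of $m$ shows that $\gamma_2\mathsf{B}(0)=\mathsf{B}(0)$, and then that $\gamma_1\mathsf{B}(0)=\mathsf{B}(0)$. So $\mathsf{B}(m)=\mathsf{B}_k$ for all $m$. Since $d$ was arbitrary, both assertions of the theorem follow from \eqref{eq:Bm}.
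\end{proof}

\end{document}
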